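\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Flux}{{\rm Flux}}
\newcommand{\id}{{\rm id}}

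\begin{document}

\title[Centralizers of symplectomorphisms]{The $C^r$ generic symplectomorphism has trivial centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Smale's question on centralizers for symplectic diffeomorphisms in every finite regularity class. On any closed connected symplectic manifold, and for $2\le r<\infty$, the $C^r$-generic symplectomorphism commutes with no $C^r$ diffeomorphism other than its own powers. The same holds for Hamiltonian diffeomorphisms. In neither case does the property hold on an open and dense set.

We also show that trivial centralizer is $C^r$-dense in every Hamiltonian isotopy class, and among the volume-preserving diffeomorphisms of any closed connected manifold of dimension at least two.

Density comes from a local perturbation of the $r$-th derivative. Genericity fails in some Hamiltonian isotopy classes, so it requires a global input. This is a closing lemma for symplectomorphisms whose powers accumulate on the identity, which we deduce from the Arnold conjecture.
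\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected smooth manifold and let $f\in\Diff^r(M)$. We write
\[\Z^r(f)=\{g\in\Diff^r(M): gf=fg\},\]
and we say that $f$ has \emph{trivial centralizer} if $\Z^r(f)$ is the cyclic group $\langle f\rangle$. Smale's twelfth problem \cite{Sm} asks how common this is. In the form given in \cite{BCW}, it has three parts:

\medskip
\centerline{\em Is trivial centralizer dense? Is it generic? Is it open and dense?}
\medskip

Kopell \cite{Ko} answered all three affirmatively on the circle for $r\ge2$. For $r=1$, Bonatti, Crovisier and Wilkinson proved genericity, first among symplectic and volume-preserving diffeomorphisms \cite{BCWcons} and then in general \cite{BCW}. With Vago, they showed that the third answer is negative in $\Diff^1(M)$ and in the symplectic setting \cite{BCVW}. For $r\ge2$ and $\dim M\ge 2$ there are results under hyperbolicity \cite{PY,Fi} or partial hyperbolicity \cite{Bu1}, and partial results for area-preserving maps of the sphere \cite{Bu2}. Damjanovi\'c, Wilkinson and Xu \cite{DWX} take the open case $r\geq 2$ as the starting point for their study of diffeomorphisms with large centralizer; see also \cite{DWWX1,DWWX2}.

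Symplectic diffeomorphisms are a natural test for this problem. In high regularity, KAM theory produces persistent invariant tori on which the dynamics has continuous symmetries. These tori rule out transitivity, which is a key ingredient of the $C^1$ argument. Moreover, no $C^2$ closing lemma is known in dimension greater than two.

For a symplectic manifold $(M,\omega)$, let $\Symp^r(M)$ be the group of $C^r$ symplectomorphisms with the $C^r$ topology. Let $\Ham^r(M)$ be the closure in $\Symp^r(M)$ of the smooth Hamiltonian diffeomorphisms. Our main result answers all three parts of the problem in these spaces.

\begin{maintheorem}\label{main: generic}
Let $(M,\omega)$ be a closed, connected symplectic manifold, let $2\le r<\infty$ be an integer, and let $\X$ be $\Symp^r(M)$ or $\Ham^r(M)$.
\begin{enumerate}
\item There is a residual set of $f\in\X$ with $\Z^r(f)=\langle f\rangle$.
\item There is a nonempty open subset of $\X$ in which the diffeomorphisms with uncountable centralizer are dense.
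\end{enumerate}
\end{maintheorem}

The commuting diffeomorphisms in (1) are not assumed to be symplectic. In particular, the generic $f$ has no $C^r$ roots and does not embed in a flow of $C^r$ diffeomorphisms.

The first half of the proof uses only local perturbations, and it applies more widely. Let $\Omega$ be a symplectic form or a volume form on $M$, with $\dim M\ge2$. In the symplectic case let $\G$ be the group of smooth Hamiltonian diffeomorphisms. In the volume case let $\G$ be the group generated by the flows of smooth divergence-free vector fields. By a \emph{class} we mean a nonempty closed subset $\X$ of the group $\Diff^r_\Omega(M)$ of $\Omega$-preserving diffeomorphisms such that $f\psi\in\X$ whenever $f\in\X$ and $\psi\in\G$. Examples are $\Diff^r_\Omega(M)$ itself, $\Ham^r(M)$, and the closure of any Hamiltonian isotopy class.

\begin{maintheorem}\label{main: class}
Let $2\le r<\infty$ be an integer and let $\X\subset\Diff^r_\Omega(M)$ be a class.
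\begin{enumerate}
\item The diffeomorphisms with trivial centralizer are dense in $\X$.
\item For a residual set of $f\in\X$, every element of $\Z^r(f)$ is a $C^{r-1}$ limit of powers of $f$.
\end{enumerate}
\end{maintheorem}

Call $f$ \emph{recurrent} if $f^{k_i}\to\id$ in the $C^1$ topology for some sequence $k_i\to\infty$. By (2), recurrence is the only obstruction to generic triviality. It is a real obstruction.

\begin{remark}\label{rem: KAM}
Let $R_\alpha$ be a Diophantine translation of $\TT^{2n}$. The elements of $R_\alpha\G$ have mean rotation vector $\alpha$. By KAM theory \cite{He,Ka}, there is $r_0$ such that those which are sufficiently $C^{r_0}$-close to $R_\alpha$ are smoothly conjugate to $R_\alpha$. So Theorem~\ref{main: class}(1) is false for $r=\infty$.

For $r_0\le r<\infty$, the condition that $f^{k_i}\to\id$ in $C^r$ along some sequence $k_i\to\infty$ defines a $G_\delta$ set, which is dense near $R_\alpha$ in the closure of $R_\alpha\G$. Thus the generic element of this class near $R_\alpha$ has uncountable centralizer, although trivial centralizer is dense.
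\end{remark}

Hence Theorem~\ref{main: generic} cannot be proved by local perturbations alone. The missing ingredient is the following closing lemma, whose proof changes the flux and uses Floer theory.

\begin{maintheorem}\label{main: closing}
Let $1\le r\le\infty$. Every recurrent $f\in\Symp^r(M)$ is a $C^r$ limit of smooth symplectomorphisms that have a periodic point.
\end{maintheorem}

For volume-preserving diffeomorphisms we obtain the following.

\begin{coro}\label{coro: volume}
Let $\mu$ be a volume form on $M$, with $\dim M\ge2$, and let $2\le r<\infty$ be an integer. Trivial centralizer is dense in $\Diff^r_\mu(M)$. It is generic if $\dim M=2$ or $\chi(M)\ne0$.
\end{coro}

\begin{remark}
Two cases are not settled here: genericity and density in $\Symp^\infty(M)$, and genericity in $\Diff^r_\mu(M)$ when $\dim M\ge3$ and $\chi(M)=0$. Remark~\ref{rem: KAM} shows that the first cannot follow from local perturbations.
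\end{remark}

Here is the idea behind Theorem~\ref{main: class}. Along a finite piece of the orbit of $x$, we add to $f$ an oscillation of wavelength $\rho$ and amplitude about $\epsilon\rho^r$. Suppose that $g$ commutes with the perturbation and moves $x$ off this piece of orbit. Then $g$ must absorb the sum of these oscillations at the two ends of the piece. We choose the piece and the direction of oscillation so that this is incompatible with a given bound on the $C^r$ norm of $g$. We know nothing about the lower derivatives of $g$ beyond this bound, but a finite difference of high order eliminates them. The length of the piece does not depend on $x$ or on $\rho$. This uniformity lets us pass from orbits to all of $M$.

Several of the ideas come from earlier work. The division into a local step and a global step, and the use of compact sets of commuting maps, follow \cite{BCW}; a similar filtration by compact sets is central in \cite{DWX}. Herman \cite{He} used the loss of derivatives in cohomological equations to obstruct $C^r$ conjugacies on the circle. Theorem~\ref{main: class}(2) is an analogue of King's weak closure theorem \cite{Ki} and of results of Yoccoz on the circle \cite{Yo}. Adjusting the flux before applying Floer theory is a step in the closing lemmas for surfaces \cite{CPZ,EH}. Theorem~\ref{main: generic}(2) is an easy consequence of Birkhoff's normal form, in the spirit of \cite{BCVW}.

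\section{Preliminaries}

Throughout, $d=\dim M\ge2$. Except in the proof of Theorem~\ref{main: closing}, $r\ge2$ is a fixed integer.

\subsection{Bounded sets of diffeomorphisms}
Fix a finite atlas in whose charts $\Omega$ is the standard form. We assume that each chart extends to a neighborhood of the closure of its domain. Let $\|g\|_k$ be the supremum of the norms of the derivatives of orders $1,\dots,k$ of all local expressions of $g$. Fix also an embedding of $M$ in a Euclidean space, and let $d_k(f,f')$ be the supremum of the norms of the derivatives of $f-f'$ of orders $0,\dots,k$, computed in the atlas. Every point of a class $\X$ has a closed $d_r$-ball around it in $\X$ that is complete. In particular, $\X$ is a Baire space.

\begin{definition}
For $K\ge1$, let $\B_K$ be the $C^0$ closure of
\[\{g\in\Diff^r(M): \|g\|_r\le K,\ \|g^{-1}\|_1\le K\}.\]
Let $Z_K(f)$ be the set of elements of $\B_K$ that commute with $f$.
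\end{definition}

By the Arzel\`a--Ascoli theorem, $\B_K$ is a compact subset of $\Diff^{r-1}(M)$. In charts, each $g\in\B_K$ satisfies $\|(Dg)^{-1}\|\le K$, its derivatives of orders $1,\dots,r-1$ are bounded by $K$, and $D^{r-1}g$ is locally $K$-Lipschitz. Every element of $\Z^r(f)$ lies in $Z_K(f)$ for all large $K$. Compactness gives the following.

\begin{lemma}\label{lemma: usc}
If $f_i\to f$ uniformly and $g_i\in Z_K(f_i)$, then a subsequence of $(g_i)$ converges in $C^{r-1}$ to an element of $Z_K(f)$.
\end{lemma}

\subsection{Periodic points}
Let $G$ denote ${\rm Sp}(d,\RR)$ in the symplectic case and ${\rm SL}(d,\RR)$ in the volume case. The \emph{return derivative} of a periodic point $p$ of minimal period $q$ is $D_pf^q$. We regard it as an element of $G$, and we call its eigenvalues the eigenvalues of $p$.

\begin{lemma}\label{lemma: derivative}
Let $p$ be a periodic point of $f\in\Diff^r_\Omega(M)$ with return derivative $A$. For $B\in G$ close to the identity there is $\psi\in\G$, supported near $p$, such that $p$ is periodic for $f\psi$ with the same minimal period and with return derivative $AB$. Moreover $\psi\to\id$ in $C^\infty$ as $B\to I$.
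\end{lemma}

\begin{proof}
Write $B=e^Y$ and regard $Y$ as a linear vector field in a chart centered at $p$. Multiply the quadratic primitive of $\iota_Y\Omega$ by a fixed bump function whose support contains no other point of the orbit. Let $\psi$ be the time-one map of the corresponding vector field.
\end{proof}

Call $f$ \emph{elementary} if $f^q$ has finitely many fixed points for each $q\ge1$. An elementary map has infinite order. The next lemma is part of Robinson's Kupka--Smale theorem \cite{Ro}. We recall the proof to show that it stays within a class.

\begin{lemma}\label{lemma: KS}
Elementary diffeomorphisms are dense in every class $\X$.
\end{lemma}

\begin{proof}
Let $\U_q\subset\X$ be the open set on which all fixed points of $f^q$ are nondegenerate. It suffices to show, by induction on $q$, that $\U_q$ is dense. Let $f\in\U_1\cap\dots\cap\U_{q-1}$. By Lemma~\ref{lemma: derivative} we may assume that the finitely many points of period less than $q$ have no $q$-th root of unity as an eigenvalue. The other fixed points of $f^q$ then form a compact set $P$ of points of minimal period $q$.

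For $x\in P$ there are vector fields, generating flows in $\G$, that span $T_xM$ and vanish at the other points of the orbit. By compactness, finitely many such fields $Y_1,\dots,Y_m$ suffice to make
\[(t,x)\mapsto (x,f_t^q(x)),\qquad f_t=f\circ\exp(t_1Y_1)\circ\dots\circ\exp(t_mY_m),\]
transverse to the diagonal for small $t\in\RR^m$. By Sard's theorem, $f_t\in\U_q$ for almost every small $t$.
\end{proof}

\subsection{Facts from symplectic geometry}\label{ss: facts}
These are used only in Sections~\ref{sec: closing} and~\ref{sec: final}. The flux of a smooth symplectic isotopy $(h_t)_{0\le t\le1}$ with $h_0=\id$ is the class $\Flux(h_t)\in H^1(M;\RR)$ whose value on a loop $\gamma$ is the symplectic area of the cylinder swept out by $h_t(\gamma)$. The flow of a symplectic vector field $X$ has flux $[\iota_X\omega]$. Flux is additive under composition of isotopies, and $\Flux(fh_tf^{-1})=(f^{-1})^*\Flux(h_t)$ for every symplectomorphism $f$. See \cite[Chapter 10]{MS}.

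\begin{enumerate}
\item[(S1)] (Zehnder \cite{Ze}.) Smooth symplectomorphisms are dense in $\Symp^r(M)$ for every $r\ge1$.
\item[(S2)] (Weinstein; see \cite[Chapter 10]{MS}.) Given $\delta>0$, every smooth symplectomorphism sufficiently $C^1$-close to the identity is the endpoint of a symplectic isotopy that moves points less than $\delta$ and has flux of norm less than $\delta$.
\item[(S3)] (Banyaga \cite{Ba}.) The endpoint of a symplectic isotopy with zero flux is a Hamiltonian diffeomorphism.
\item[(S4)] (Fukaya--Ono \cite{FO}, Liu--Tian \cite{LT}.) Every smooth Hamiltonian diffeomorphism of a closed symplectic manifold has a fixed point. This follows by approximation from the Arnold conjecture for nondegenerate maps, proved in those papers.
\item[(S5)] (Birkhoff; see \cite[Appendix 7]{Ar}.) Let $F$ be a smooth symplectic germ at a fixed point with eigenvalues $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_n}$, where $\alpha_1,\dots,\alpha_n,2\pi$ are rationally independent. Then there are Darboux coordinates $z=(x,y)$ and a polynomial $H$ in the variables $I_j=(x_j^2+y_j^2)/2$ such that $F(z)=\phi_H(z)+O(|z|^{r+1})$. Here $\phi_H$ is the time-one map of $H$.
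\end{enumerate}

\section{Proof of Theorem \ref{main: class}}

\subsection{A lemma on sequences of matrices}
We write vectors as columns and covectors as rows, and $J$ is the standard symplectic matrix. Given $A_j\in G$, a vector $w$ and covectors $\xi,\ell$, we set
\[w_j=A_jw,\qquad \xi_j=\xi A_j^{-1},\qquad \ell_j=\ell A_j^{-1}.\]
The pairings $\xi_jw_j$ and $\ell_jw_j$ do not depend on $j$. In the symplectic case, if $w=J\xi^T$ then $w_j=J\xi_j^T$ for all $j$.

\begin{lemma}\label{lemma: window}
For every $R>0$ there is $L\geq 1$ with the following property. For any $A_{-L},\dots,A_L\in G$ with $A_0=I$, there are integers $-L\le a<b\le L$, a vector $w$ and nonzero covectors $\xi,\ell$ such that $\xi w=0$, $\ell w=1$, and
\begin{equation}\label{eq: window}
\sum_{j=a}^{b-1}\frac1{|w_j|\,|\xi_j|^r}\ \ge\ R\left(\frac{|\ell_a|}{|\xi_a|^r}+\frac{|\ell_b|}{|\xi_b|^r}\right).
\end{equation}
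In the symplectic case we can take $w=J\xi^T$.
\end{lemma}

\begin{proof}
We will choose a unit covector $\xi$. We then let $w$ be a unit vector in its kernel, equal to $J\xi^T$ in the symplectic case, and we put $\ell=w^T$. Since $r\ge2$, we can fix $T\ge1$ with $2^{1+r/2}R\,T^{1-r}\le1$.

\emph{Case 1: there are $a<0<b$ with $\|A_a^{-1}\|>T$ and $\|A_b^{-1}\|>T$.} Let $u,u'$ be unit covectors at which $A_a^{-1}$ and $A_b^{-1}$ attain their norms, with signs chosen so that $\langle u,u'\rangle\ge0$. Put $\xi=(u+u')/|u+u'|$. Its inner product with each of $u,u'$ is at least $1/\sqrt2$. So for $j=a,b$ we have $|\xi_j|\ge\|A_j^{-1}\|/\sqrt2$, while $|\ell_j|\le\|A_j^{-1}\|$. The right side of \eqref{eq: window} is therefore at most $1$. The term $j=0$ on the left equals $1$.

\emph{Case 2: $\|A_j^{-1}\|\le T$ for all $j$ in one of the intervals $[0,L]$ and $[-L,0]$.} Let $[a,b]$ be this interval, and let $\xi$ be any unit covector. Since $\det A_j=1$, we have $\|A_j\|\le T^{d-1}$ on $[a,b]$. The left side of \eqref{eq: window} is at least $LT^{1-d-r}$, and the right side is at most $2RT^{1+r(d-1)}$. It suffices to take $L$ large in terms of $R$, $r$ and $d$.
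\end{proof}

\subsection{Marking a piece of orbit}
The next proposition is the main step.

\begin{prop}\label{prop: one orbit}
Given $K,C\ge1$ and $\epsilon>0$, there is $L\geq 1$ with the following property. Let $f\in\Diff^r_\Omega(M)$ with $\|f\|_1<C$,, and let $x$ be a point such that the points $x_j=f^j(x)$, $|j|\le L$, are distinct. Then there are $\psi_\rho\in\G$, defined for small $\rho>0$, such that the maps $f_\rho=f\psi_\rho$ satisfy:
\begin{enumerate}
\item $\psi_\rho$ is supported within distance $O(\rho)$ of $\{x_j:|j|\le L\}$;
\item $d_r(f_\rho,f)\le\epsilon$, and $d_{r-1}(f_\rho,f)\to0$ as $\rho\to0$;
\item if $\rho_i\to0$ and $g_i\in Z_K(f_{\rho_i})$ converge to $g$, then $g(x)=f^j(x)$ for some $|j|\le2L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta>0$ be a constant, fixed in Step 1, that depends only on $\epsilon$, $C$, the atlas and the embedding. Let $L$ be given by Lemma~\ref{lemma: window} for $R=2^rK^2/\eta$. At each $x_j$ use a chart of the atlas, translated so that $x_j$ is the origin. Let $A_j\in G$ be the matrix of $D_xf^j$ in these charts, and take $a,b,w,\xi,\ell$ from Lemma~\ref{lemma: window}. Put
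\[\alpha_j=\frac{\eta}{|w_j|\,|\xi_j|^r},\qquad S=\sum_{j=a}^{b-1}\alpha_j,\qquad N=b-a,\qquad B=A_bA_a^{-1}.\]

We will test the commutation relation with a finite difference. Let
\[e=\pi\frac{\xi_a^T}{|\xi_a|^2},\qquad e'=\pi B^{-1}\frac{\xi_b^T}{|\xi_b|^2}.\]
Since $\xi_b=\xi_aB^{-1}$, we have $\xi_ae=\xi_ae'=\pi$. Let $\Delta_ev(z)=v(z+e)-v(z)$, and define
\[\Delta v=(\Delta_e^r\Delta_{e'}^rv)(0).\]
This involves only the values of $v$ on the finite set $Q=\{se+s'e': s,s'=0,\dots,r\}$. The functional $\Delta$ vanishes on polynomials of degree at most $r$, and
\begin{equation}\label{eq: cos}
\Delta\big(z\mapsto\cos(\xi_az)\big)=4^r.
\end{equation}
If $D^{r-1}v$ is $K$-Lipschitz on a large enough ball, then $|\Delta_h^rv|\le K|h|^r$ for the vectors $h$ and at the points we use. Applying this with $h=e$ and with $h=Be'$ gives
\begin{equation}\label{eq: differences}
|\Delta v|\le\frac{(2\pi)^rK}{|\xi_a|^r},\qquad |\Delta(v\circ B)|\le\frac{(2\pi)^rK}{|\xi_b|^r}.
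\end{equation}

\medskip
\noindent\textbf{Step 1: the perturbation.}
Let $\chi$ be a bump function on $\RR^d$ equal to $1$ near the origin, and let $\sigma$ be large. For $a\le j<b$ put $H_j(z)=\alpha_j\chi(z/\sigma)\sin(\xi_jz)$. Define a compactly supported vector field by
\[U_j=J\nabla H_j\qquad\text{or}\qquad U_j=|\xi_j|^{-2}\big((\partial_{\xi_j^T}H_j)\,w_j-(\partial_{w_j}H_j)\,\xi_j^T\big)\]
in the symplectic and volume cases respectively. The first is Hamiltonian and the second is divergence-free. In both cases, where $\chi(\cdot/\sigma)$ is identically $1$,
\begin{equation}\label{eq: wave}
U_j(z)=\alpha_j\cos(\xi_jz)\,w_j.
\end{equation}
The $r$-th derivative of the right side of \eqref{eq: wave} has norm at most $\eta$. Each derivative that falls on $\chi(\cdot/\sigma)$ contributes a factor $1/\sigma$. So we can fix $\sigma$ such that, for every $j$, we have $\|D^rU_j\|\le2\eta$ and \eqref{eq: wave} holds on $A_jA_a^{-1}Q$.

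In the chart at $x_j$, for $a\le j<b$, let $\psi_\rho$ be the time-one map of the field $\rho^rU_j(z/\rho)$. Let $\psi_\rho$ be the identity elsewhere. For small $\rho$ these supports are disjoint, $\psi_\rho\in\G$, and (1) holds. After rescaling by $\rho$, the map $\psi_\rho$ is the time-$\rho^{r-1}$ map of $U_j$. Thus
\begin{equation}\label{eq: psi}
\psi_\rho(\rho z)=\rho z+\rho^rU_j(z)+O(\rho^{2r-1}),
\end{equation}
where the error is measured in the $C^r$ norm in $z$. It follows that $\psi_\rho\to\id$ in $C^{r-1}$ and that $\limsup_{\rho\to 0}\|D^r\psi_\rho\|\le2\eta$.

Since $D^rf$ is uniformly continuous, the chain rule gives
\[D^r(f\psi_\rho)-D^rf=Df\cdot D^r\psi_\rho+o(1),\]
and the differences of lower order tend to $0$. Hence $\limsup_{\rho\to 0} d_r(f_\rho,f)\le C_0C\eta$, where $C_0$ depends only on the atlas and the embedding. We take $\eta=\epsilon/(2C_0C)$, and (2) holds for small $\rho$.

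\medskip
\noindent\textbf{Step 2: the oscillations add up.}
Let $z\in Q$, and consider the point with coordinates $\rho z$ in the chart at $x_a$. We claim that for $a\le j\le b$, in the chart at $x_j$,
\begin{equation}\label{eq: sum}
f_\rho^{j-a}(\rho z)=f^{j-a}(\rho z)+\rho^r\Big(\sum_{k=a}^{j-1}\alpha_k\Big)\cos(\xi_az)\,w_j+o(\rho^r).
\end{equation}
This is clear for $j=a$. Suppose it holds for some $j<b$. As $r\ge2$, the left side equals $\rho A_jA_a^{-1}z+o(\rho)$. By \eqref{eq: psi}, \eqref{eq: wave} and the identity $\xi_jA_jA_a^{-1}=\xi_a$, applying $\psi_\rho$ adds $\rho^r\alpha_j\cos(\xi_az)w_j+o(\rho^r)$. Near $x_j$ the derivative of $f$ is $A_{j+1}A_j^{-1}+o(1)$, and $A_{j+1}A_j^{-1}$ sends $w_j$ to $w_{j+1}$. So applying $f$ gives \eqref{eq: sum} for $j+1$.

\medskip
\noindent\textbf{Step 3: the commutation relation at scale $\rho$.}
Let $\rho=\rho_i\to0$ and $g_i\to g$ be as in (3). The convergence is in $C^{r-1}$, hence in $C^1$, and $g\in Z_K(f)$. Suppose that (3) fails. Then the points $y_j=g(x_j)=f^j(g(x))$, $|j|\le L$, are all different from the points $x_k$, $|k|\le L$. So $f_\rho=f$ on a fixed neighborhood of the $y_j$ when $i$ is large. For $z\in Q$, the relation $g_if_\rho^N=f_\rho^Ng_i$ therefore becomes
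\begin{equation}\label{eq: commute}
g_i\big(f_\rho^N(\rho z)\big)=f^N\big(g_i(\rho z)\big).
\end{equation}

Fix charts of the atlas at $y_a$ and $y_b$. Let $P_i$ and $P_i'$ be the Taylor polynomials of degree $r-1$ of $g_i$ at $x_a$ and at $x_b$. Their coefficients are bounded. Write
\[g_i(\rho z)=P_i(\rho z)+\rho^rv_i(z)\ \text{ near }x_a,\qquad g_i(\rho z)=P_i'(\rho z)+\rho^rv_i'(z)\ \text{ near }x_b.\]
The maps $v_i$ and $v_i'$ are defined on balls that exhaust $\RR^d$. They vanish to order $r-1$ at $0$, and their derivatives of order $r-1$ are $K$-Lipschitz. In particular they are uniformly bounded and uniformly Lipschitz on bounded sets.

The right side of \eqref{eq: commute} is
\[f^N\big(P_i(\rho z)\big)+\rho^r\,Df^N(y_a)\,v_i(z)+o(\rho^r).\]
For the left side we use \eqref{eq: sum} with $j=b$, the uniform convergence $Dg_i\to Dg$, and the fact that $f^N(\rho z)/\rho\to Bz$. We obtain
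\[P_i'\big(f^N(\rho z)\big)+\rho^r\,v_i'(Bz)+\rho^rS\cos(\xi_az)\,Dg(x_b)\,w_b+o(\rho^r).\]

The maps $f^N\circ P_i$ and $P_i'\circ f^N$ are $C^r$ near the origin, and their $r$-th derivatives are equicontinuous in $i$. So at the points $\rho z$, $z\in Q$, each of them agrees with a polynomial of degree $r$ up to $o(\rho^r)$. Applying $\Delta$ to both sides of \eqref{eq: commute}, dividing by $\rho^r$ and using \eqref{eq: cos}, we get
\begin{equation}\label{eq: identity}
4^rS\,Dg(x_b)\,w_b=Df^N(y_a)\,\Delta v_i-\Delta(v_i'\circ B)+o(1).
\end{equation}

\medskip
\noindent\textbf{Step 4: the contradiction.}
Differentiating $gf^N=f^Ng$ at $x_a$ gives $Dg(x_b)^{-1}Df^N(y_a)=B\,Dg(x_a)^{-1}$. Multiply \eqref{eq: identity} on the left by $\ell_b\,Dg(x_b)^{-1}$. Since $\ell_bw_b=1$ and $\ell_bB=\ell_a$, the result is
\[4^rS=\ell_a\,Dg(x_a)^{-1}\Delta v_i-\ell_b\,Dg(x_b)^{-1}\Delta(v_i'\circ B)+o(1).\]
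By \eqref{eq: differences} and the bound $\|(Dg)^{-1}\|\le K$, we conclude that
\[S\le\Big(\frac\pi2\Big)^rK^2\left(\frac{|\ell_a|}{|\xi_a|^r}+\frac{|\ell_b|}{|\xi_b|^r}\right).\]
By \eqref{eq: window}, $S$ is at least $\eta R=2^rK^2$ times the same positive bracket. This is a contradiction, since $\pi/2<2$.
\end{proof}

\subsection{From orbits to the whole manifold}
Let $\Oo(K,L,\delta)$ be the set of $h\in\Diff^r(M)$ such that every $g\in Z_K(h)$ satisfies $d_{r-1}(g,h^j)<\delta$ for some $|j|\le L$. By Lemma~\ref{lemma: usc}, this set is open for the distance $d_{r-1}$.

\begin{prop}\label{prop: global}
Given $K,C\ge1$ and $\epsilon>0$, there is $L=L(K,C,\epsilon)$ with the following property. For every elementary $f\in\Diff^r_\Omega(M)$ with $\|f\|_1<C$, and every $\delta>0$, there is
\[f'\in f\G\cap\Oo(K,L,\delta)\quad\text{with}\quad d_r(f',f)\le\epsilon\quad\text{and}\quad d_{r-1}(f',f)<\delta.\]
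\end{prop}

It is essential that $L$ does not depend on $\delta$.

\begin{proof}
Let $L$ be twice the integer given by Proposition~\ref{prop: one orbit}. Fix $i\ge1$. The periodic points of $f$ are countable, so there is a $1/i$-dense finite set $\{x^1,\dots,x^p\}$ such that the points $f^j(x^s)$, for $|j|\le L$ and $1\le s\le p$, are all distinct. Let $\V_s$ be the set of $h\in\Diff^r(M)$ such that every $g\in Z_K(h)$ sends $x^s$ to a point at distance less than $1/i$ from $\{f^j(x^s):|j|\le L\}$. By Lemma~\ref{lemma: usc}, $\V_s$ is $C^0$-open.

Starting from $h_0=f$, we define $h_s=h_{s-1}\psi^s$ by applying Proposition~\ref{prop: one orbit} to $h_{s-1}$ at the point $x^s$. At each step we take $\rho$ so small that:
\begin{itemize}
\item the support of $\psi^s$ misses the previous supports and the orbit pieces of the other points $x^{s'}$;
\item $\|h_s\|_1<C$ and $d_{r-1}(h_s,f)<1/i$;
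\item $h_s\in\V_1\cap\dots\cap\V_s$.
\end{itemize}
The first condition ensures that $h_{s-1}^j(x^s)=f^j(x^s)$ for $|j|\le L$. Membership in $\V_s$ for small $\rho$ then follows from Proposition~\ref{prop: one orbit}(3) and Lemma~\ref{lemma: usc}. Membership in the earlier sets is preserved because they are $C^0$-open. Put $f_i=h_p$. The supports are disjoint, so $d_r(f_i,f)\le\epsilon$.

We claim that $f_i\in\Oo(K,L,\delta)$ for all large $i$. Since $f_i^j\to f^j$ in $C^{r-1}$ for each $j$, it suffices by Lemma~\ref{lemma: usc} to show that any limit $g$ of a subsequence of maps $g_i\in Z_K(f_i)$ equals $f^j$ for some $|j|\le L$.

The finite sets above become dense as $i\to\infty$, and the $g_i$ converge uniformly. So the closed sets $F_j=\{x: g(x)=f^j(x)\}$, $|j|\le L$, cover $M$. Two of them can meet only in the finite set $P$ of points of period at most $2L$. As $d\ge2$, the set $M\setminus P$ is connected and dense. It therefore lies in a single $F_j$, and $g=f^j$.
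\end{proof}

\subsection{Proof of Theorem \ref{main: class}}
We first prove (2). For each integer $K\ge1$, the set $\X\cap\bigcup_L\Oo(K,L,1/K)$ is open in $\X$. It is dense by Lemma~\ref{lemma: KS} and Proposition~\ref{prop: global}. Let $f$ lie in the intersection of these sets, and let $g\in\Z^r(f)$. For all large $K$ we have $g\in Z_K(f)$, so $g$ is at $d_{r-1}$-distance less than $1/K$ from a power of $f$. This proves (2).

To prove (1), we must arrange that these powers stabilize. Let $f_1\in\X$ be elementary. Let $\epsilon>0$ be so small that the closed $d_r$-ball of radius $2\epsilon$ around $f_1$ in $\X$ is complete, and let $C$ be such that $\|\cdot\|_1<C$ on this ball. Before making any perturbation, fix a nondecreasing sequence of integers
\[L_K\ge L(K,C,2^{-K}\epsilon),\qquad K\ge1.\]
We construct elementary maps $f_K\in\X$, numbers $\delta_K\searrow0$, and decreasing $d_{r-1}$-closed neighborhoods $\V_K$ of $f_K$ in $\X$ for the distance $d_{r-1}$, starting from $\V_1=\X$. We require that $d_r(f_{K+1},f_K)\le2^{1-K}\epsilon$, and that every $h\in\V_{K+1}$ satisfy:
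\begin{enumerate}
\item[(a$_K$)] $d_{r-1}(h^j,h^{j'})>2\delta_K$ for distinct $j,j'$ with $|j|,|j'|\le L_{K+1}$;
\item[(b$_K$)] $h\in\Oo(K,L_K,\delta_K)$.
\end{enumerate}

Suppose that $f_K$ and $\V_K$ are given. Since $f_K$ has infinite order, it satisfies (a$_K$) for some $\delta_K<1/K$, which we take smaller than $\delta_{K-1}$. Conditions (a$_K$) and (b$_K$) are open for $d_{r-1}$. Apply Proposition~\ref{prop: global} to $f_K$ with a sufficiently small $\delta\le\delta_K$. This gives $f'$ in the $d_{r-1}$-interior of $\V_K$ that satisfies both conditions, with $d_r(f',f_K)\le2^{-K}\epsilon$. Let $f_{K+1}$ be an elementary map very close to $f'$, and let $\V_{K+1}$ be a small closed $d_{r-1}$-ball around it.

The maps $f_K$ converge in $C^r$ to some $f\in\X$ with $d_r(f,f_1)\le2\epsilon$. This limit lies in every $\V_K$. Let $g\in\Z^r(f)$. For all large $K$, condition (b$_K$) gives $|j_K|\le L_K$ with $d_{r-1}(g,f^{j_K})<\delta_K$. Then $d_{r-1}(f^{j_K},f^{j_{K+1}})<2\delta_K$, and (a$_K$) forces $j_K=j_{K+1}$. So $j_K$ is eventually equal to some $j$. Since $\delta_K\to0$, we get $g=f^j$. By Lemma~\ref{lemma: KS}, this proves (1). \qed

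\begin{coro}\label{coro: criterion}
If the recurrent elements of a class $\X$ form a nowhere dense set, then trivial centralizer is generic in $\X$.
\end{coro}

\begin{proof}
Let $f$ satisfy Theorem~\ref{main: class}(2), and suppose that some $g\in\Z^r(f)$ is not a power of $f$. Then $f^{j_i}\to g$ in $C^1$ for some sequence with $|j_i|\to\infty$. Passing to a subsequence, we may assume that $k_i=|j_{i+1}-j_i|\to\infty$. Since $\Diff^1(M)$ is a topological group, $f^{k_i}\to\id$ in $C^1$. So $f$ is recurrent.
\end{proof}

\section{Recurrent symplectomorphisms}\label{sec: closing}

\subsection{Proof of Theorem \ref{main: closing}}
Let $f\in\Symp^r(M)$ be recurrent, and let $\U$ be a neighborhood of $f$. Choose a linear map $c\mapsto X_c$ from $H^1(M;\RR)$ to the smooth symplectic vector fields, with $[\iota_{X_c}\omega]=c$. Let $\phi_c^t$ be the flow of $X_c$. There are a neighborhood $\U'$ of $f$ and constants $C\ge1$ and $\delta>0$ such that:
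\begin{itemize}
\item $\phi_c^1F\in\U$ whenever $F\in\U'$ and $|c|<\delta$;
\item the elements of $\U'$ are $C$-Lipschitz;
\item $C\delta$ is less than the convexity radius of $M$.
\end{itemize}

By recurrence, some power $f^k$ with $k\ge1$ lies in the open $C^1$ neighborhood of the identity that (S2) provides for $\delta$. By (S1) there is a smooth $F\in\U'$ such that $h=F^k$ also lies in this neighborhood. Let $(h_t)$ be the isotopy from the identity to $h$ given by (S2), and put $\beta=\Flux(h_t)$. Then $|\beta|<\delta$.

We claim that $F^*\beta=\beta$. Since $F$ commutes with $h$, the isotopy $(Fh_tF^{-1})$ also goes from the identity to $h$. Both isotopies keep each point $x$ within distance $C\delta$ of $x$. Geodesic interpolation therefore shows that the two cylinders swept out by any loop are homotopic relative to their boundary. They have the same symplectic area, so $(F^{-1})^*\beta=\beta$.

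Now put $c=-\beta/k$ and $f'=\phi_c^1F\in\U$. The symplectic isotopy
\[t\longmapsto\phi_c^t\,\big(F\phi_c^tF^{-1}\big)\cdots\big(F^{k-1}\phi_c^tF^{1-k}\big)\,h_t\]
ends at $(f')^k$. Since $F^*c=c$, its flux is $kc+\beta=0$. By (S3), $(f')^k$ is Hamiltonian, and by (S4) it has a fixed point. \qed

\begin{remark}
The map $(f')^k$ need not be close to the identity, because we have no control of the derivatives of $F^j$ for $0<j<k$. This is why we need the Arnold conjecture in full, and not only its elementary version near the identity.
\end{remark}

\subsection{Destroying recurrence robustly}
Call a periodic point \emph{expanding} if it has an eigenvalue of modulus greater than $1$ and does not have the eigenvalue $1$. Having an expanding periodic point is a $C^1$-open condition. It implies that $\|Df^k\|\to\infty$ as $k\to\infty$, so it excludes recurrence.

Call a periodic point of a symplectomorphism \emph{elliptic} if its eigenvalues are simple and lie on the unit circle. The eigenvalues $\pm1$ of a symplectic matrix have even multiplicity, and matrices with simple eigenvalues are dense in ${\rm Sp}(d,\RR)$. So by Lemma~\ref{lemma: derivative}, a small perturbation makes any given periodic point either expanding or elliptic.

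\begin{lemma}\label{lemma: flatten}
Let $p$ be an elliptic periodic point of minimal period $q$ of a smooth symplectomorphism $f$. There is $\psi\in\G$, arbitrarily $C^r$-close to the identity, such that $p$ has minimal period $q$ for $f\psi$ and the following holds. In some Darboux coordinates centered at $p$, we have $(f\psi)^q=\phi_H$ near $p$, where $H$ is a polynomial in $I_1,\dots,I_n$. Moreover, $D\phi_H(0)$ has infinite order.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma: derivative} we may assume that (S5) applies to $f^q$ at $p$. Then $\theta=\phi_H^{-1}f^q$ satisfies $\theta(z)=z+O(|z|^{r+1})$. So $\theta$ is given near $0$ by a smooth generating function $W=O(|z|^{r+2})$, with the convention that the zero function generates the identity.

With $\chi$ a bump function as before, the functions $W_\rho=\chi(\cdot/\rho)W$ tend to $0$ in $C^{r+1}$ as $\rho\to0$. They generate symplectomorphisms $\theta_\rho$ that are supported near $p$, coincide with $\theta$ near $p$, and tend to the identity in $C^r$. The functions $tW_\rho$ generate a symplectic isotopy supported in a ball, so $\theta_\rho\in\G$. Near $p$ we have $(f\theta_\rho^{-1})^q=f^q\theta^{-1}=\phi_H$.
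\end{proof}

\begin{lemma}\label{lemma: expanding}
If a smooth symplectomorphism $f$ has a periodic point, then $f$ is a $C^r$ limit of elements of $f\G$ that have an expanding periodic point.
\end{lemma}

\begin{proof}
We may assume that the periodic point $p$ is elliptic and, by Lemma~\ref{lemma: flatten}, that $f^q=\phi_H$ on a ball around $p$ that is disjoint from its first $q-1$ iterates. Fix a circle $\Gamma=\{I_1=c,\ I_2=\dots=I_n=0\}$ in this ball, with $c>0$. The map $f^q$ acts on $\Gamma$ as a rotation.

Let $H_1$ be a function of $I_1,\dots,I_n$ that is compactly supported in the ball and equal to $I_1$ near $\Gamma$. Replacing $f$ by $f\phi_{tH_1}$ changes the rotation angle by $t$. For arbitrarily small $t$, then, all points of $\Gamma$ become periodic with the same minimal period.

At a point of $\Gamma$, the return derivative $A$ now fixes a nonzero vector $v$ tangent to $\Gamma$. Apply Lemma~\ref{lemma: derivative} at this point, with a symplectic matrix $B$ close to $I$ such that $Bv=\lambda v$ and $\lambda>1$. Then $ABv=\lambda v$. One more application of Lemma~\ref{lemma: derivative} makes the eigenvalues simple, and the point becomes expanding.
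\end{proof}

\section{Proof of Theorem \ref{main: generic} and Corollary \ref{coro: volume}}\label{sec: final}

\begin{proof}[Proof of Theorem \ref{main: generic}]
(1) By Corollary~\ref{coro: criterion}, it suffices to show that every nonempty open set $\U\subset\X$ contains a nonempty open set with no recurrent element. We may assume that $\U$ contains a recurrent element. Then $\U$ contains a smooth map with a periodic point. For $\Symp^r(M)$ this is Theorem~\ref{main: closing}, and for $\Ham^r(M)$ it follows directly from (S4). By Lemma~\ref{lemma: expanding}, $\U$ contains a map with an expanding periodic point. No map near this one is recurrent.

(2) Let $\U\subset\X$ be the set of maps that have an elliptic fixed point. It is open, because a simple eigenvalue of a symplectic matrix cannot leave the unit circle under small perturbations. It is nonempty, as one sees by cutting off a suitable linear combination of $I_1,\dots,I_n$ in a Darboux chart.

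Smooth maps are dense in $\U$. By Lemma~\ref{lemma: flatten}, a dense set of $f\in\U$ coincide with some $\phi_H$ on a ball $\{I_1+\dots+I_n<c\}$, which is then $f$-invariant. For every smooth function $H_1$ of $I_1,\dots,I_n$ that is compactly supported in this ball, the flow of $H_1$ commutes with $f$. So $\Z^r(f)$ is uncountable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro: volume}]
Density is Theorem~\ref{main: class}(1). If $d=2$, then $\mu$ is a symplectic form and Theorem~\ref{main: generic} applies.

Suppose that $d\ge3$ and $\chi(M)\ne0$. If $f$ is recurrent, then some positive power of $f$ is homotopic to the identity, so $f$ has a periodic point by the Lefschetz theorem. Hyperbolic matrices are dense in ${\rm SL}(d,\RR)$ for $d\ge3$. Indeed, a matrix with simple eigenvalues splits into at least two real blocks of size one or two, and these can be rescaled without changing the determinant. By Lemma~\ref{lemma: derivative}, $f$ is therefore a limit of maps with an expanding periodic point. So the recurrent elements of $\Diff^r_\mu(M)$ are nowhere dense, and Corollary~\ref{coro: criterion} applies.
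\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} V.~I. Arnold, \emph{Mathematical methods of classical mechanics}, 2nd ed., Graduate Texts in Mathematics 60, Springer, 1989.

\bibitem{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978), 174--227.

\bibitem{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, Local density of diffeomorphisms with large centralizers, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 925--954.

\bibitem{BCWcons} C. Bonatti, S. Crovisier and A. Wilkinson, $C^1$-generic conservative diffeomorphisms have trivial centralizer, \emph{J. Mod. Dyn.} 2 (2008), 359--373.

\bibitem{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 109 (2009), 185--244.

\bibitem{Bu1} L. Burslem, Centralizers of partially hyperbolic diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 24 (2004), 55--87.

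\bibitem{Bu2} L. Burslem, Centralizers of area preserving diffeomorphisms on $S^2$, \emph{Proc. Amer. Math. Soc.} 133 (2005), 1101--1108.

\bibitem{CPZ} D. Cristofaro-Gardiner, R. Prasad and B. Zhang, Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms, arXiv:2110.02925.

\bibitem{DWWX1} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, The symmetries of affine $K$-systems and a program for centralizer rigidity, arXiv:2504.09084.

\bibitem{DWWX2} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, On ergodicity and symmetry for affine systems, arXiv:2611.14187.

\bibitem{DWX} D. Damjanovi\'c, A. Wilkinson and D. Xu, Transitive centralizer and fibered partially hyperbolic systems, arXiv preprint, 2023.

\bibitem{EH} O. Edtmair and M. Hutchings, PFH spectral invariants and $C^\infty$ closing lemmas, arXiv:2110.02463.

\bibitem{Fi} T. Fisher, Trivial centralizers for Axiom A diffeomorphisms, \emph{Nonlinearity} 21 (2008), 2505--2517.

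\bibitem{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, \emph{Topology} 38 (1999), 933--1048.

\bibitem{He} M. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 49 (1979), 5--233.

\bibitem{Ka} N. Karaliolios, Local rigidity of Diophantine translations in higher-dimensional tori, \emph{Regul. Chaotic Dyn.} 23 (2018), 12--25.

\bibitem{Ki} J. King, The commutant is the weak closure of the powers, for rank-1 transformations, \emph{Ergodic Theory Dynam. Systems} 6 (1986), 363--384.

\bibitem{Ko} N. Kopell, Commuting diffeomorphisms, in \emph{Global Analysis}, Proc. Sympos. Pure Math. XIV, Amer. Math. Soc., 1970, 165--184.

\bibitem{LT} G. Liu and G. Tian, Floer homology and Arnold conjecture, \emph{J. Differential Geom.} 49 (1998), 1--74.

\bibitem{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

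\bibitem{PY} J. Palis and J.-C. Yoccoz, Rigidity of centralizers of diffeomorphisms, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 22 (1989), 81--98.

\bibitem{Ro} R.~C. Robinson, Generic properties of conservative systems, \emph{Amer. J. Math.} 92 (1970), 562--603.

\bibitem{Sm} S. Smale, Mathematical problems for the next century, \emph{Math. Intelligencer} 20 (1998), no.~2, 7--15.

\bibitem{Yo} J.-C. Yoccoz, Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle, \emph{Ast\'erisque} 231 (1995), 89--242.

\bibitem{Ze} E. Zehnder, Note on smoothing symplectic and volume-preserving diffeomorphisms, in \emph{Geometry and Topology}, Lecture Notes in Math. 597, Springer, 1977, 828--854.

\end{thebibliography}

\end{document}
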